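\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Oe}{\mathrm{Oe}}
\newcommand{\Mah}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Clustered Weil numbers]{Clustered Weil numbers and curves with many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oesterl\'e's bound is the best upper bound that Weil's explicit formulas give for the number of rational points of a curve of genus $g$ over $\mathbb{F}_q$. We prove that, for every $q$ and every sufficiently large $g$, it can be lowered by a power of $g$. The gain is at least $g^{0.237}$ for all $q$, and at least $g^{1/3}$ for $q\ge 5$.

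The Frobenius eigenvalues of a curve close to the bound gather in very narrow clusters of unequal weights. We show that algebraic integers cannot do so, whatever their degrees and multiplicities. The proof combines Thue's method with potential theory on the circle.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb{F}_q$, and let $N_q(g)$ be the largest possible number of its rational points. Weil's inequality $N_q(g)\le q+1+2g\sqrt q$ is far from the truth when $g$ is large compared to $q$, as Ihara discovered in \cite{ihara}. Drinfeld and Vl\u{a}du\c{t} proved in \cite{dv} that, for fixed $q$,
\begin{equation}\label{DV}
N_q(g)\le(\sqrt q-1+o(1))\,g.
\end{equation}

These results are instances of the method of explicit formulas, introduced by Serre in \cite{serre83}. Call a non-constant trigonometric polynomial
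\[f(\theta)=1+2\sum_{n\ge1}c_n\cos n\theta\]
{\em admissible} if $f\ge0$ and $c_n\ge 0$ for all $n$. Every such polynomial gives
\[N_q(g)\le B_f(g):=1+\frac{g+\sum c_nq^{n/2}}{\sum c_nq^{-n/2}}.\]
Oesterl\'e found an explicit choice of $f$ which is optimal for $q\ge3$, see \cite{serrebook}. In order to include every possible choice when $q=2$ as well, we define {\em Oesterl\'e's bound} by
\[\Oe_q(g)=\inf\{B_f(g)\mid f\text{ admissible}\}.\]

The inequality $N_q(g)\le\Oe_q(g)$ is attained by the Hermitian, Suzuki and Ree curves, and after rounding by many curves of small genus. It has been lowered in numerous cases by using the fact that the Frobenius eigenvalues are algebraic integers, together with geometric arguments: see the work of Serre \cite{serrebook}, Lauter \cite{lauter}, Howe and Lauter \cite{hl}, and Hallouin, Moustrou and Perret \cite{hmp}. These improvements concern particular pairs $(q,g)$, or families in which $q$ grows with $g$. For a fixed field and a large genus, Oesterl\'e's bound has remained the best general one since the 1980s. To our knowledge, it was not known for any $q$ whether $N_q(g)=\lfloor\Oe_q(g)\rfloor$ can hold for infinitely many $g$.

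We prove that it cannot, and that the difference grows like a power of the genus. Set
\[\gamma_q=1-\frac{2(\sqrt q+1)}{3\sqrt q+1}\left(1+(\sqrt q-1)^2\,\frac{\log(1-1/q)}{\log q}\right).\]

\begin{theorem}\label{main}
Let $q$ be a prime power and let $\gamma<\gamma_q$. Then, for every sufficiently large $g$,
\[N_q(g)\le \Oe_q(g)-g^{\gamma}.\]
\end{theorem}

One has $\gamma_2=0.2370\ldots$, $\gamma_3=0.2925\ldots$, $\gamma_4=0.3207\ldots$ and $\gamma_q>1/3$ for $q\ge5$.

The theorem will be derived from a statement on algebraic integers in which curves play no part. We write $\T$ for the unit circle and $dw$ for its Haar probability measure. Fourier coefficients and $L^2$-norms on $\T$ are taken with respect to $dw$.

\begin{definition}
A Weil set is a non-empty finite multiset $Z$ of algebraic integers of modulus $\sqrt q$ which is stable, with its multiplicities, under $\mathrm{Gal}(\bar{\mathbb{Q}}/\mathbb{Q})$. Its angular measure is the probability measure $\mu_Z=\frac1{|Z|}\sum_{z\in Z}\delta_{z/\sqrt q}$ on $\T$.
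\end{definition}

If a curve comes within $g^\gamma$ of Oesterl\'e's bound, we will see that its angular measure has two properties. On a large scale, it follows an explicit density which is not constant. On a small scale, it is concentrated near the points where $w^DA(w)$ is real, with $D$ close to $\log_qg$ and $A$ a Laurent polynomial of much smaller degree. The next result limits how far these two properties can coexist.

\begin{theorem}\label{weil}
Let $0\le\gamma<1$ and let $\rho$ be a continuous probability density on $\T$. Consider a sequence of triples $(D,Z,A)$, where $D$ is an integer tending to infinity, $Z$ is a Weil set and $A\in\mathbb{R}[w,w^{-1}]$. Assume that
\begin{enumerate}
\item $\mu_Z$ converges weakly to $\rho\,dw$, and $\mu_Z(J)=O(1/D)$ uniformly for arcs $J$ of length $1/D$;
\item $\max_\T|A|=1$, and the exponents of $A$ lie in $[-\ell,\ell]$ with $\ell=o(D)$;
\item $\int|\Im(w^DA(w))|^2\,d\mu_Z\le q^{-(1-\gamma)D}$.
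\end{enumerate}
Then
\begin{equation}\label{energy}
(1-\gamma)\|\rho\|_2^2+\frac4{\log q}\sum_{n\ge1}\frac{|\hat\rho(n)|^2}{n}\le1.
\end{equation}
\end{theorem}

For $\gamma=0$, the conclusion is that $\rho=1$. This is an equidistribution statement in the spirit of Bilu's theorem \cite{bilu}, but the numbers $z/\sqrt q$ need not have small height. Note also that the coefficients of $A$ are arbitrary real numbers. It is this freedom which allows us to treat every genus and every admissible $f$.

Inequality (\ref{energy}) is an energy inequality. Such inequalities go back to Schur \cite{schur} and express that a non-zero discriminant is at least $1$ in absolute value; see \cite{serrebourbaki} for the case of Frobenius eigenvalues, and \cite{smith,oss} for recent developments. However, a discriminant only detects narrow clusters when they contain many distinct conjugates. In our situation, nothing prevents $Z$ from consisting of a few Galois orbits with huge multiplicities, each having at most one element in each cluster.

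To deal with such orbits we use Thue's method. We build an auxiliary polynomial in which $z$ and $(z^2/q)^D$ are treated as independent variables, and we bound its order of vanishing with a Wronskian. This way of handling large powers of an algebraic number of unbounded degree was used by Amoroso, Masser and Zannier \cite{amz}, following Beukers \cite{beukers}, to prove bounded height theorems. To obtain information on the distribution, we construct the polynomial by Minkowski's theorem with a weight, as in the variational principle of \cite{suz,yuan} and in \cite{smith}.

Section \ref{reduction} deduces Theorem \ref{main} from Theorem \ref{weil}, which is proved in Section \ref{dio}.

\section{Explicit formulas and a reduction}\label{reduction}
Let $C$ be a curve of genus $g\ge1$ over $\mathbb{F}_q$. Put $N_n=|C(\mathbb{F}_{q^n})|$, $N=N_1$ and $\lambda=(N-1)/g$. We need the following standard facts, for which \cite{serrebook} is a general reference.

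\begin{enumerate}
\item The $2g$ eigenvalues of Frobenius form a Weil set $Z$, and $N_n=q^n+1-\sum_{z\in Z}z^n$. We write $\mu=\mu_Z$. This measure is invariant under complex conjugation.
\item Since $N_n\ge N$, we have $\hat\mu(n)=r(n)-d_n$ for $n\ge1$, where
\[r(n)=\frac{q^{n/2}}{2g}-\frac\lambda2\,q^{-n/2},\qquad d_n=\frac{N_n-N}{2g\,q^{n/2}}\ge0.\]
We set $r(0)=1$ and $r(-n)=r(n)$.
\item For an admissible $f$, we have $0\le c_n\le1$ and
\begin{equation}\label{explicit}
\int f\,d\mu+2\sum_{n\ge1} c_nd_n=1+2\sum_{n\ge1} c_nr(n)=\frac{B_f(g)-N}{g}\sum_{n\ge1} c_nq^{-n/2}.
\end{equation}
Every term on the left is non-negative.
\end{enumerate}

Suppose that Theorem \ref{main} fails for some $\gamma$, which we may take in $[0,\gamma_q)$. Then there is a sequence of curves $C$ with $g\to\infty$, and of admissible polynomials $f$, such that $B_f(g)-N\le g^\gamma$. All limits in this section are taken along this sequence, which we freely replace by a subsequence. Implied constants may depend on $q$ and $\gamma$.

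As $c_n\le1$, we have $B_f(g)\ge(\sqrt q-1)g$. Together with (\ref{DV}), this gives $\lambda\to\sqrt q-1$. Let $D$ be the least integer such that $q^D\ge(4+\sqrt q)g$, and put
\[M=2D,\qquad E=g^{\gamma-1}\asymp q^{-(1-\gamma)D}.\]
By (\ref{explicit}),
\begin{equation}\label{slack}
\int f\,d\mu=O(E)\qquad\text{and}\qquad\sum_{n\ge1} c_nd_n=O(E).
\end{equation}
Our first task is to determine the shape of $f$.

\begin{lemma}\label{shape}
There is a real polynomial $F$ of degree at most $M$ such that $\|F\|_2\to1$ and $\int|F|^2d\mu=O(E)$. Moreover, there is a positive integer $\ell=o(M)$ such that $c_n\ge1/M$ for $1\le n\le M-\ell$.
\end{lemma}
\begin{proof}
For $n>M$ we have $d_n=r(n)-\hat\mu(n)\ge q^D/(2g)-\lambda/2-1\ge1$. Hence $\tau=2\sum_{n>M}c_n$ is $O(E)$. The trigonometric polynomial
\[1+\tau+2\sum_{n=1}^Mc_n\cos n\theta\]
lies between $f$ and $f+2\tau$. By the Fej\'er--Riesz theorem it equals $|F(e^{i\theta})|^2$ for a real polynomial $F=\sum_{j=0}^MF_jw^j$. This proves the first assertion.

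Let $u(\theta)=\sum_{n\ge1}q^{-n/2}(1-\cos n\theta)$ and $a=\frac12\sum_{n\ge1}n^2q^{-n/2}$. Then $u(\theta)\sim a\theta^2$ at $0$, and $u(\theta)\gg\theta^2$ on $[-\pi,\pi]$. For any admissible polynomial, the middle term of (\ref{explicit}) can be written as
\begin{equation}\label{rayleigh}
1-\frac\lambda{\sqrt q-1}+\lambda\int_{-\pi}^\pi fu\,\frac{d\theta}{2\pi}+\frac1g\sum_{n\ge1} c_nq^{n/2}.
\end{equation}
We compare $f$ with the admissible polynomial $f^*$ proportional to
\[\Big|\sum_{j=1}^{M^*-1}\sin(\pi j/M^*)e^{ij\theta}\Big|^2,\qquad M^*=M-\lfloor\sqrt M\rfloor.\]
Its first coefficient is $c_1^*=\cos(\pi/M^*)$. Since $1-\cos n\theta\le n^2(1-\cos\theta)$, we get $\int f^*u\,\frac{d\theta}{2\pi}\le a\pi^2/M^{*2}$. For $f^*$, the quantity (\ref{rayleigh}) is non-negative and its last term is $O(q^{-\sqrt M/2})$. For $f$, it is $O(E)$ and its last term is non-negative. Subtracting, and recalling that $|F|^2\le f+2\tau$, we find
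\begin{equation}\label{dirichlet}
M^2\int_{-\pi}^\pi|F(e^{i\theta})|^2u(\theta)\,\frac{d\theta}{2\pi}\le a\pi^2+o(1).
\end{equation}

The real measures $M^{-1/2}\sum_jF_j\delta_{j/M}$ on $[0,1]$ have bounded total variation, so we may assume that they converge weakly. Their Fourier transforms $M^{-1/2}F(e^{i\xi/M})$ then converge locally uniformly to the Fourier transform $H_\infty$ of the limit. Let $H$ be equal to $M^{-1/2}F(e^{i\xi/M})$ for $|\xi|\le\pi M$ and to $0$ elsewhere. By (\ref{dirichlet}), $\int\xi^2|H|^2d\xi$ is bounded, so $H\to H_\infty$ in $L^2(\mathbb{R})$. Using Fatou's lemma in (\ref{dirichlet}), we obtain
\[\frac1{2\pi}\int|H_\infty|^2d\xi=1,\qquad\frac1{2\pi}\int\xi^2|H_\infty|^2d\xi\le\pi^2.\]
Thus the limit measure has a real density $\phi\in H^1(\mathbb{R})$, supported in $[0,1]$, with $\int\phi^2=1$ and $\int\phi'^2\le\pi^2$. This is the equality case of Wirtinger's inequality, so $\phi(x)=\pm\sqrt2\sin\pi x$ on $[0,1]$. Consequently, uniformly for $1\le n\le M$,
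\[c_n=\frac1{2\pi}\int|H(\xi)|^2\cos(n\xi/M)\,d\xi=\int\phi(x)\phi(x+n/M)\,dx+o(1).\]
The last integral is a continuous function of $n/M$ which is positive on $[0,1)$. The second assertion follows.
\end{proof}

\begin{proposition}\label{cluster}
Let $\gamma<\gamma'<1$ and
\[\rho(w)=1-(\sqrt q-1)\sum_{n\ge1}q^{-n/2}\Re w^n.\]
There are Laurent polynomials $A$ such that, for large $g$, the triples $(D,Z,A)$ satisfy the assumptions of Theorem \ref{weil} with $\gamma'$ in place of $\gamma$.
\end{proposition}
\begin{proof}
By (\ref{slack}) and Lemma \ref{shape},
\begin{equation}\label{moments}
\hat\mu(n)=r(n)+O(ME)\qquad\text{for }|n|\le M-\ell.
\end{equation}
Hence $\hat\mu(n)\to\hat\rho(n)$ for each $n$, so $\mu\to\rho\,dw$. (This limit distribution is well known, see \cite{tv}.) We also get $\sum_{|n|\le D}|\hat\mu(n)|=O(1)$. Integrating the translates of the Fej\'er kernel of degree $D$ shows that arcs of length $1/D$ have mass $O(1/D)$. This is assumption (1).

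We now show that a small multiple of $F$ has negligible middle coefficients. Put $b_j=\sum_iF_i\,r(j-i)$. By the Cauchy--Schwarz inequality, $\int Fw^{-j}d\mu=O(\sqrt E)$ for all $j$. Since $\sum|F_i|=O(\sqrt M)$, (\ref{moments}) gives
\[b_j=O(\sqrt E+M^{3/2}E)=O(\sqrt E)\qquad\text{for }\ell\le j\le M-\ell.\]
Let
\[S_n=r(n+1)+r(n-1)-(q^{1/2}+q^{-1/2})\,r(n).\]
Then $S_n=0$ for $|n|\ge2$, $S_{\pm1}=1+\lambda/2-1/(2g)\asymp1$ and $S_0=O(1)$. Set $S=\sum S_nw^n$. The coefficient of $w^j$ in $SF$ is $b_{j+1}+b_{j-1}-(q^{1/2}+q^{-1/2})b_j$, which is $O(\sqrt E)$ for $\ell<j<M-\ell$. Deleting these terms from $w^{-D}SF$ leaves a Laurent polynomial
\[U=w^DA_++w^{-D}A_-,\qquad\int|U|^2d\mu=O(M^2E),\]
where $A_+$ and $A_-$ have real coefficients and exponents in $[-\ell,\ell]$.

We must check that $U$ is not small everywhere. By Bernstein's inequality, a polynomial of degree at most $M$ is at least half its maximal modulus on some arc of $\T$ of length $1/M$. On such an arc, any monic quadratic polynomial reaches a modulus $\gg M^{-2}$. So multiplication by a monic quadratic polynomial divides the maximum on $\T$ by at most $O(M^2)$. In particular $\max|SF|\gg M^{-2}$, and therefore $\max|U|\gg M^{-2}$.

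Put $A_-^*(w)=A_-(1/w)$ and
\[A_1=A_+-A_-^*,\qquad A_2=(w-w^{-1})(A_++A_-^*).\]
On $\T$ we have $\Im(w^DA_1)=\Im U$ and $\Im(w^DA_2)=2\,\Im w\cdot\Re U$. Since $|U|\le|A_+-A_-^*|+|A_++A_-^*|$, the previous paragraph shows that $\max|A_i|\gg M^{-4}$ for $i=1$ or $i=2$. For this $i$, the polynomial $A=A_i/\max|A_i|$ satisfies assumption (2), and
\[\int|\Im(w^DA)|^2d\mu=O(M^{10}E).\]
This is at most $q^{-(1-\gamma')D}$ for large $g$, which is assumption (3).
\end{proof}

For the density of Proposition \ref{cluster}, we have $\hat\rho(n)=-\frac12(\sqrt q-1)q^{-|n|/2}$ when $n\neq0$. Hence
\[\|\rho\|_2^2=\frac{3\sqrt q+1}{2(\sqrt q+1)},\qquad4\sum_{n\ge1}\frac{\hat\rho(n)^2}n=-(\sqrt q-1)^2\log\Big(1-\frac1q\Big).\]
With these values, the conclusion of Theorem \ref{weil} reads $\gamma'\ge\gamma_q$. Taking $\gamma'$ strictly between $\gamma$ and $\gamma_q$ gives a contradiction. So Theorem \ref{weil} implies Theorem \ref{main}.

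Three remarks on the scope of Theorem \ref{main} are in order.
\begin{enumerate}
\item The gain is $o(g)$, so the constant $\sqrt q-1$ in (\ref{DV}) is not affected. It cannot be when $q$ is a square, see \cite{ihara}.
\item The threshold on $g$ has to depend on $q$, because of the Hermitian, Suzuki and Ree curves. We have not made it explicit.
\item With $x=\sqrt q$, the inequality $\gamma_q>1/3$ is equivalent to
\[-\frac{(x-1)^2\log(1-x^{-2})}{2\log x}>\frac2{3(x+1)}.\]
For $x\ge3$, the left-hand side exceeds $2/(9\log x)$, and $3\log x\le x+1$. The remaining values are $\gamma_5=0.338\ldots$, $\gamma_7=0.359\ldots$ and $\gamma_8=0.366\ldots$
\end{enumerate}

\section{Weil numbers}\label{dio}
We turn to Theorem \ref{weil}. Let us first recall the properties of the {\em Mahler measure} that we need, see \cite[\S1.6]{bg}. For a Laurent polynomial $F$ in $k$ variables, it is defined by $\Mah(F)=\exp\int_{\T^k}\log|F|$. It is multiplicative, and it is at least the Mahler measure of the highest or lowest coefficient of $F$ with respect to any variable. Call {\em width} of $F$ the sum, over all variables, of the difference between the largest and the smallest exponent. If $F$ has width $d$ and $\|F\|_1$ is the sum of the moduli of its coefficients, then
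\begin{equation}\label{mahler}
\Mah(F)\le\max_{\T^k}|F|\le\|F\|_1\le2^d\Mah(F).
\end{equation}
We will also use the following consequence of discrete Fourier inversion, which we call {\em sampling}. If the exponents of a Laurent polynomial in one variable lie among $m$ consecutive integers, then its maximum on $\T$ is at most $m$ times its maximum on any $m$ equally spaced points of $\T$.

From now on, we assume that the hypotheses of Theorem \ref{weil} hold and that (\ref{energy}) fails. We may take $\ell$ to be a positive integer. Since $Z$ is stable under complex conjugation, $\rho(\bar w)=\rho(w)$ and the $\hat\rho(n)$ are real. Choose $0<\beta<\frac12(1-\gamma)\log q$ so close to the upper limit that
\[\En:=\sum_{n\ge1}\frac{\hat\rho(n)^2}n+\frac\beta2\|\rho\|_2^2>\frac{\log q}4.\]
We can then fix $\kappa$ with
\begin{equation}\label{kappa}
\frac\En2+\frac{\log q}8<\kappa<\En.
\end{equation}
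Put
\[\varepsilon=e^{-\beta D},\qquad\Phi(w)=\sum_{n\ge1}\frac{\hat\rho(n)}n\Re w^n+\frac\beta2\rho(w),\qquad\Theta(v)=\frac{A(v)}{A(1/v)}.\]
Note that $\varepsilon\ge q^{-D/2}$. The series converges absolutely by the Cauchy--Schwarz inequality. Thus $\Phi$ is continuous on $\T$, with $\Phi(\bar w)=\Phi(w)$ and $\int\Phi\rho\,dw=\En$. The rational function $\Theta$ has modulus $1$ on $\T$ and commutes with complex conjugation.

Fix an integer $K\ge1$ and put $L=2KD$. For $u\in\T$, let
\[J_u=\{w\in\T\mid u=w^{2D}e^{iy}\text{ for some }y\in[-\varepsilon,\varepsilon]\}.\]
This is a union of $2D$ arcs of length $\varepsilon/D$, centred at the $2D$-th roots of $u$. A {\em Fekete set} for $u$ is a set $W=\{w_1,\ldots,w_L\}\subset J_u$ maximizing
\[\Delta(W)=\prod_{a<b}|w_a-w_b|\ \prod_ae^{L\Phi(w_a)}.\]
This quantity is the modulus of the determinant of the matrix $(w_a^ne^{L\Phi(w_a)})$, where $1\le a\le L$ and $-KD<n\le KD$.

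\begin{lemma}\label{fekete}
Let $W$ be a Fekete set for $u$, let $h$ be a Laurent polynomial with exponents in $(-KD,KD]$, and put $\|h\|_W=\max_W|h|e^{L\Phi}$. Let $C_0=\beta/2+\max|\Phi|$. Then, uniformly in $u$ and $h$ as $D\to\infty$:
\begin{enumerate}
\item $\log\Delta(W)\le L^2\big(\En/2+\beta/(4K)+o(1)\big)$;
\item $|h|e^{L\Phi}\le L\|h\|_W$ on $J_u$;
\item the coefficients of $h$ have modulus at most $e^{(C_0+o(1))L}\|h\|_W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\vartheta=1-1/D$. For $x\in\T$ we have $|1-\vartheta x|^2=D^{-2}+\vartheta|1-x|^2$. Hence $|1-x|\le\vartheta^{-1/2}|1-\vartheta x|$ in all cases, and $|1-x|\le\varepsilon|1-\vartheta x|$ if $|1-x|\le\varepsilon/D$. Let $x_1,\ldots,x_{2D}$ be the centres of the arcs, let $n_k$ be the number of points of $W$ in the $k$-th arc, and let $p_n=\sum_aw_a^n$. Taking $x=w_a/w_b$ and expanding the logarithm, we get
\[\sum_{a\ne b}\log|w_a-w_b|\le-\sum_{n\ge1}\frac{\vartheta^n|p_n|^2}n-\beta D\sum_kn_k(n_k-1)+o(L^2).\]
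Here the error term contains $L\log D$, which compensates for the diagonal $a=b$, and $-\frac12L^2\log\vartheta$.

From $|p_n|^2\ge2L\hat\rho(n)\Re p_n-L^2\hat\rho(n)^2$ and dominated convergence,
\[\sum_{n\ge1}\frac{\vartheta^n|p_n|^2}n\ge2L\sum_a\sum_{n\ge1}\frac{\hat\rho(n)}n\Re w_a^n-L^2\sum_{n\ge1}\frac{\hat\rho(n)^2}n-o(L^2).\]
From $n_k^2\ge2K\rho(x_k)n_k-K^2\rho(x_k)^2$ and the uniform continuity of $\rho$,
\[\beta D\sum_kn_k^2\ge\beta L\sum_a\rho(w_a)-\frac\beta2L^2\|\rho\|_2^2-o(L^2).\]
Finally $\beta D\sum n_k=\beta L^2/(2K)$. Altogether,
\[\sum_{a\ne b}\log|w_a-w_b|+2L\sum_a\Phi(w_a)\le L^2\Big(\En+\frac\beta{2K}+o(1)\Big),\]
which is (1).

By Cramer's rule, $h(w)e^{L\Phi(w)}$ is a linear combination of the values $h(w_a)e^{L\Phi(w_a)}$. The coefficient of index $a$ has modulus $\Delta(W')/\Delta(W)$, where $W'$ is obtained by replacing $w_a$ with $w$. This is at most $1$ for $w\in J_u$, which gives (2).

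For (3), write $w^{KD-1}h=\sum_{l=0}^{2D-1}w^lh_l(w^{2D})$ with $\deg h_l<K$. The set $J_u$ is invariant under the $2D$-th roots of unity. Averaging over them shows that $|h_l|\le\max_{J_u}|h|$ on an arc of length $2\varepsilon$. By Lagrange interpolation at $K$ equally spaced points of this arc, the coefficients of $h_l$ are $O_K(\varepsilon^{-K}\max_{J_u}|h|)$. Since $\varepsilon^{-K}=e^{\beta L/2}$, (3) follows from (2).
\end{proof}

We can now construct the auxiliary polynomial. For $n\in\mathbb{Z}$, write $X^{[n]}=X^n$ if $n\ge0$ and $X^{[n]}=(q/X)^{-n}$ if $n<0$. Thus $(\sqrt q\,w)^{[n]}=q^{|n|/2}w^n$. Put $\delta'=\lceil\sqrt{D\ell}\,\rceil$, so that $\ell=o(\delta')$ and $\delta'=o(D)$.

\begin{proposition}\label{aux}
There are positive integers $K$ and $\delta$, independent of $D$, with the following property. For large $D$, there is a non-zero Laurent polynomial
\[P(X,t,V)=\sum_{-KD<n\le KD}\ \sum_{j=0}^\delta\ \sum_{i=0}^{\delta'}c_{n,j,i}\,X^{[n]}t^jV^i,\]
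whose coefficients $c_{n,j,i}$ are integers of modulus at most $e^{O(D)}$, such that
\begin{equation}\label{small}
|A(v)|^\delta\,\big|P\big(\sqrt q\,w,\ w^{2D}\Theta(v)e^{iy},\ \sqrt q\,v\big)\big|\le e^{L(\kappa-\Phi(w))}
\end{equation}
for all $w,v\in\T$ and $y\in[-\varepsilon,\varepsilon]$.
\end{proposition}
\begin{proof}
By (\ref{kappa}), we can choose $K$ and $\eta>0$ such that
\[\kappa_0+3\eta\le\kappa,\qquad\text{where }\kappa_0=\frac\En2+\frac\beta{4K}+\frac{\log q}8.\]
Choose a Laurent polynomial $\omega$ with $e^{\Phi-\eta}\le|\omega|\le e^\Phi$ on $\T$, and an integer $b$ such that its exponents lie in $[-b,b]$. Put
\[m=\delta+K(2b+1),\qquad m'=\delta'+2\delta\ell+1,\]
where $\delta$ is a large constant, to be fixed below, such that $m$ is even. Let $\mathcal T=\{t\mid t^m=-1\}$ and $\mathcal T'=\{v\mid v^{m'}=1\}$. For each $(t,v)\in\mathcal T\times\mathcal T'$, choose a Fekete set $W_{t,v}$ for $t/\Theta(v)$. As $\mathcal T$ has no real element, we can arrange that $W_{\bar t,\bar v}=\overline{W_{t,v}}$.

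Let us temporarily allow complex coefficients $c=(c_{n,j,i})$ in $P$, and the larger ranges $0\le j<m$, $0\le i<m'$. Consider the linear map between spaces of dimension $Lmm'$ given by
\[\Lambda c=\Big(P(\sqrt q\,w,t,\sqrt q\,v)\,e^{L\Phi(w)}\Big)_{t\in\mathcal T,\ v\in\mathcal T',\ w\in W_{t,v}}.\]
It is the composition of three maps. The first is diagonal, with entries $q^{(|n|+i)/2}\ge1$ whose geometric mean is $q^{L/8+o(L)}$. The second is evaluation on $\mathcal T\times\mathcal T'$, which is $\sqrt{mm'}$ times a unitary map. The third is block diagonal, and its blocks are the matrices studied in Lemma \ref{fekete}. Parts (1) and (3) of that lemma give, for the Euclidean norms,
\begin{equation}\label{det}
|\det\Lambda|^{1/(Lmm')}\le e^{(\kappa_0+o(1))L},\qquad\|c\|\le e^{(C_0+o(1))L}\|\Lambda c\|.
\end{equation}
Complex conjugation permutes the rows of $\Lambda$, so the Gram matrix $\Lambda^*\Lambda$ is real.

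We now keep only the coordinates with $j\le\delta$ and $i\le\delta'$. They form a proportion $\sigma=(\delta+1)/m+o(1)$ of all coordinates. Let $\Gamma$ be the corresponding principal minor of $\Lambda^*\Lambda$. Then $|\det\Lambda|^2/\Gamma$ is the determinant of a Schur complement, whose eigenvalues are at least the smallest eigenvalue of $\Lambda^*\Lambda$. By (\ref{det}),
\[\Gamma^{1/(2Lmm')}\le\exp\big(L(\kappa_0+(1-\sigma)C_0+o(1))\big).\]
Minkowski's theorem in dimension $d=\sigma Lmm'$ provides a non-zero integer vector $c$, supported on these coordinates, with
\[\|\Lambda c\|\le\sqrt d\ \Gamma^{1/(2d)}\le\exp\Big(L\Big(\frac{\kappa_0+(1-\sigma)C_0}\sigma+o(1)\Big)\Big).\]
Since $(\delta+1)/m\to1$ as $\delta\to\infty$, we can fix $\delta$ so that $\|\Lambda c\|\le e^{(\kappa_0+\eta)L}$ for large $D$. By (\ref{det}), $\|c\|\le e^{O(D)}$.

It remains to prove (\ref{small}). Fix $y\in[-\varepsilon,\varepsilon]$ and write
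\[\Pi(w,v)=P\big(\sqrt q\,w,\ w^{2D}\Theta(v)e^{iy},\ \sqrt q\,v\big).\]
First let $v\in\mathcal T'$. The exponents of $w$ in $\omega(w)^L\Pi(w,v)$ lie among $L+2D\delta+2bL=2Dm$ consecutive integers. There are $2Dm$ equally spaced points $w\in\T$ for which $t=w^{2D}\Theta(v)e^{iy}$ belongs to $\mathcal T$. Such a point lies in $J_{t/\Theta(v)}$, so $|\omega^L\Pi|\le L\|\Lambda c\|$ there, by Lemma \ref{fekete}(2). Sampling gives
\[|\Pi(w,v)|\le2DmL\,e^{L(\kappa_0+2\eta-\Phi(w))}\qquad(w\in\T,\ v\in\mathcal T').\]
Next fix $w\in\T$. Then $A(1/v)^\delta\Pi(w,v)$ is a Laurent polynomial in $v$, with exponents among the $m'$ integers of $[-\delta\ell,\delta'+\delta\ell]$. As $|A|\le1$ on $\T$, sampling on $\mathcal T'$ yields (\ref{small}) as soon as $2Dmm'L\le e^{\eta L}$.
\end{proof}

We will evaluate $P$ at the points $(z,1,z)$ with $z\in Z$. It may well vanish there, so we first remove a factor from it and then differentiate.

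\begin{proof}[Proof of Theorem \ref{weil}]
Let $P$ be given by Proposition \ref{aux} and put $\psi=2K(\kappa-\Phi)$. The right-hand side of (\ref{small}) is $e^{D\psi(w)}$, and by (\ref{kappa})
\begin{equation}\label{negative}
\int\psi\rho\,dw=2K(\kappa-\En)<0.
\end{equation}
Make the invertible change of variables $t=s\,(X^2/q)^D$ and write
\[Q(X,s,V)=P\big(X,s(X^2/q)^D,V\big)=\sum_{|k|\le BD}Q_k(s,V)X^k,\qquad B=K+2\delta.\]
The $Q_k$ lie in $\mathbb{Q}[s,V]$, have bidegree at most $(\delta,\delta')$ and are not all zero. Take their greatest common divisor, remove from it all factors $s$, and clear denominators. The result is a polynomial
\[G=G_0(V)+G_1(V)s+\cdots+G_r(V)s^r\in\mathbb{Z}[s,V],\qquad G_0G_r\ne0,\quad0\le r\le\delta.\]
Write $Q=GR$. Let $a_0,a_r\ge1$ be the contents of $G_0$ and $G_r$, and put $a=\sqrt{a_0a_r}$. Looking at extreme coefficients, we see that
\begin{equation}\label{content}
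\Mah(G)\ge a\qquad\text{and}\qquad\Mah\big(G(s,\sqrt q\,v)\big)\ge a.
\end{equation}

For $z=\sqrt q\,w\in Z$, set $s_z=(q/z^2)^D=w^{-2D}$. Let $T(z)\le\infty$ be the order of vanishing at $\xi=1$ of
\[\xi\longmapsto R(z\xi,s_z,z).\]
When $T(z)$ is finite, let $h(z)\neq0$ be the coefficient of $(\xi-1)^{T(z)}$ in the Taylor expansion of this function. The function $T$ is constant on Galois orbits, and $h$ commutes with the Galois action. We fix a small constant $\tau>0$, to be chosen in Step 3, and consider the Galois-stable multiset
\[Z'=\{z\in Z\mid T(z)\le\tau D\}.\]

{\bf Step 1:} $|Z'|=(1-o(1))|Z|$.

By assumption (1), each point has $\mu_Z$-mass $O(1/D)$. So it suffices to show that only $o(D)$ distinct numbers $z$ satisfy $T(z)>\tau D$.

If $T(z)=\infty$, then $(s_z,z)$ is a common zero of the polynomials $Q_k/G$, and $s_z\neq0$. After division by a power of $s$, these polynomials have no common factor, so two generic linear combinations of them are coprime. By B\'ezout's theorem in $\mathbb{P}^1\times\mathbb{P}^1$, there are at most $2\delta\delta'=o(D)$ such $z$.

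Now view $R$ as a polynomial in $s$ and $V$. Its coefficients span a subspace of $\mathbb{C}[X,X^{-1}]$ of dimension $\nu\le(\delta+1)(\delta'+1)=o(D)$. The Wronskian of a basis of this space is a non-zero Laurent polynomial of width $O(\nu D)$. If $\tau D<T(z)<\infty$, then $R(X,s_z,z)$ is a non-zero element of the space which vanishes to order $T(z)$ at $X=z$. The Wronskian therefore vanishes at $z$ to order at least $\tau D-\nu$. This can happen for only $O(\nu)=o(D)$ values of $z$.

{\bf Step 2:} a lower bound. We claim that
\begin{equation}\label{lower}
\prod_{z\in Z'}a\,\varepsilon^r|h(z)|\ge1.
\end{equation}
In the original variables, the factorization $Q=GR$ reads $P=\tilde G\tilde R$, where
\[\tilde G=\sum_{j=0}^rG_j(V)\,t^j(q/X^2)^{Dj},\qquad\tilde R=R\big(X,t(q/X^2)^D,V\big)\in\mathbb{Q}[X^{\pm1},t,V].\]
Both $P(X,t,V)$ and $P(qX,t,V)$ have integer coefficients. The coefficient of $t^0$ in $\tilde G(X,t,V)$ is $G_0$, and that of $t^r$ in $\tilde G(qX,t,V)$ is $q^{-Dr}X^{-2Dr}G_r$. Let $p$ be a prime and let $\alpha X^nt^jV^i$ be a term of $\tilde R$. Gauss's lemma, applied to these two factorizations, gives
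\[|\alpha|_p\le|a_0|_p^{-1}\qquad\text{and}\qquad|\alpha q^n|_p\le|q^{Dr}/a_r|_p.\]
Extend $|\cdot|_p$ to $\bar{\mathbb{Q}}$. Since $z$ and $q/z=\bar z$ are algebraic integers, we have $|z|_p=|q|_p^{\lambda_z}$ for some $\lambda_z\in[0,1]$. If $p\nmid q$, we take $\lambda_z=1/2$. In all cases the mean of $\lambda_z$ over $Z'$ is $1/2$, because $\prod_{z\in Z'}z^2=q^{|Z'|}$.

We have $R(z\xi,s_z,z)=\tilde R(z\xi,\xi^{2D},z)$. Hence $h(z)$ is the sum, over the terms of $\tilde R$, of the numbers $\alpha z^{n+i}\binom{n+2Dj}{T(z)}$. The binomial coefficients are integers, $i\ge0$, and $|\alpha z^n|_p=|\alpha|_p^{1-\lambda_z}|\alpha q^n|_p^{\lambda_z}$. Therefore
\[|h(z)|_p\le|a_0|_p^{-(1-\lambda_z)}\,|q^{Dr}/a_r|_p^{\lambda_z}.\]
So the non-zero rational number $H=\prod_{z\in Z'}h(z)$ satisfies $|H|_p\le|q^{Dr}/(a_0a_r)|_p^{|Z'|/2}$ for every $p$. By the product formula, $|H|\ge(q^{Dr/2}/a)^{|Z'|}$. As $\varepsilon\ge q^{-D/2}$, this proves (\ref{lower}).

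{\bf Step 3:} an upper bound. We first transfer (\ref{small}) from $Q$ to $R$. To a polynomial $F(s,V)$ of bidegree at most $(k,\delta')$, with $k\le\delta$, attach
\[F^\sharp(Y,v)=A(1/v)^k\,F\big(\Theta(v)(1+\varepsilon Y),\sqrt q\,v\big).\]
This is a polynomial in $Y$ and a Laurent polynomial in $v$, of width $o(D)$. Fix $x\in\T$, and apply this to $Q(\sqrt q\,x,\cdot,\cdot)$, $G$ and $R(\sqrt q\,x,\cdot,\cdot)$, with $k=\delta$, $r$ and $\delta-r$ respectively. Then $Q^\sharp=G^\sharp R^\sharp$.

By (\ref{small}) and Lagrange interpolation in $s$, at the points $\Theta(v)e^{iy}$ given by $\delta+1$ equally spaced values of $y\in[-\varepsilon,\varepsilon]$, we have $|Q^\sharp|=O(e^{D\psi(x)})$ on $\T^2$. On the other hand, for $|\Theta|=1$ and $\zeta\in\mathbb{C}$, the polynomial $\Theta(1+\varepsilon Y)-\zeta$ has Mahler measure
\[\max(\varepsilon,|\Theta-\zeta|)\ge\tfrac\varepsilon2\max(1,|\zeta|).\]
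We apply this to the roots $\zeta$ of $G(\cdot,\sqrt q\,v)$ and integrate the logarithms over $v\in\T$. Since $\Mah(A)\ge4^{-\ell}$ by (\ref{mahler}), we deduce from (\ref{content}) that
\[\Mah(G^\sharp)\ge(\varepsilon/2)^r\,\Mah(A)^r\,\Mah\big(G(s,\sqrt q\,v)\big)\ge a\varepsilon^re^{-o(D)}.\]
Using (\ref{mahler}) again, and the maximum principle in $Y$, we get
\begin{equation}\label{Rsmall}
a\varepsilon^r|R^\sharp(Y,v)|\le e^{D\psi(x)+o(D)}\qquad(|Y|\le1,\ v\in\T),
\end{equation}
uniformly in $x\in\T$.

Call $z=\sqrt q\,w\in Z$ {\em good} if $|A(w)|\ge e^{-\delta'}$ and $|s_z-\Theta(w)|\le\varepsilon$. Let us check that all but $o(|Z|)$ elements are good. The function $\log|A|$ is non-positive on $\T$, with mean at least $-\ell\log4$. So the set where $|A|<e^{-\delta'}$ has length $O(\ell/\delta')=o(1)$. It consists of $O(\ell)$ arcs, hence is covered by $o(D)$ arcs of length $1/D$, and it has $\mu_Z$-mass $o(1)$ by assumption (1). Outside this set,
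\[|s_z-\Theta(w)|=\frac{2\,|\Im(w^DA(w))|}{|A(w)|}\le2e^{\delta'}|\Im(w^DA(w))|.\]
By assumption (3), the right-hand side exceeds $\varepsilon$ on a set of mass at most $4e^{2\delta'+2\beta D}q^{-(1-\gamma)D}$, which tends to $0$ by the choice of $\beta$.

If $z$ is good, (\ref{Rsmall}) with $v=w$ gives
\begin{equation}\label{leaf}
a\varepsilon^r\,|R(\sqrt q\,x,s_z,z)|\le e^{D\psi(x)+o(D)}\qquad(x\in\T).
\end{equation}
Extend $\psi$ harmonically to both components of $\mathbb{P}^1(\mathbb{C})\setminus\T$, and add $B\,|\log|x||$. This defines a continuous function on $\mathbb{C}^*$, independent of $D$, which we still call $\psi$. The exponents of $x$ in $R$ lie in $[-BD,BD]$, so the maximum principle shows that (\ref{leaf}) holds for all $x\in\mathbb{C}^*$.

By (\ref{negative}), we can fix $\eta>0$ with $\int\psi\rho\,dw+2\eta<0$. Choose $\varrho\in(0,\frac12)$ such that $\psi(w\xi)\le\psi(w)+\eta$ whenever $w\in\T$ and $|\xi-1|\le\varrho$. Then choose $\tau=\eta/\log(1/\varrho)$. Cauchy's inequality on the circle $|\xi-1|=\varrho$ gives, for good $z\in Z'$,
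\[a\varepsilon^r|h(z)|\le\varrho^{-\tau D}e^{D(\psi(w)+\eta)+o(D)}=e^{D(\psi(w)+2\eta+o(1))}.\]
For the other elements of $Z'$, a crude bound is enough. By (\ref{content}), $\Mah(R)\le\Mah(Q)/a\le e^{O(D)}/a$. As $R$ has width $O(D)$, (\ref{mahler}) gives $\|R\|_1\le e^{O(D)}/a$. Cauchy's inequality then yields $a\varepsilon^r|h(z)|\le e^{O(D)}$.

We now average over $Z'$. By (\ref{lower}), Step 1 and the weak convergence of $\mu_Z$,
\[0\le\frac1{D|Z|}\sum_{z\in Z'}\log\big(a\varepsilon^r|h(z)|\big)\le\int\psi\rho\,dw+2\eta+o(1).\]
The right-hand side is negative for large $D$. This contradiction proves Theorem \ref{weil}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
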